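# Exact Brownian motion from bounded data: a distribution-free Komlós–Major–Tusnády theorem with optimal dependence on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that turns $n$ vectors in the unit ball of $\mathbb R^d$ into a path $B$. For every martingale difference input, $B$ is *exactly* a standard Brownian motion. For every i.i.d. input with nonsingular covariance, $B$ follows the standardized partial sums at the optimal rate $O(\log n)$, although the algorithm does not know the distribution. The same construction proves the multidimensional Komlós–Major–Tusnády theorem for isotropic vectors bounded by $\beta$, with error $O(\beta\sqrt d\log n)$. In both results the dependence on the dimension is optimal. As applications, we turn Brownian inequalities into fully empirical martingale inequalities at an additive cost $O(\log n)$. We also obtain finite-sample confidence sets of exactly the central-limit size for variances, covariance operators and means in separable Banach spaces.

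## 1. Introduction

### Previous results

Martinez-Taboada and Ramdas [1] construct confidence sets for the variance of bounded data that are valid under martingale dependence and asymptotically match Bernstein's inequality. They ask for an extension to covariance operators. The larger question behind this work is how much finite-sample validity must cost, compared with having Gaussian data.

For a scalar mean and independent data, the Gaussian width is attainable to first order [2, 3, 4, 5]. Under martingale dependence, this was recently achieved for scalar means [6] and for ellipsoids in fixed dimension [7]. These are first-order results for particular shapes of confidence set. The empirical Bernstein bounds for smooth Banach spaces and for operators [8] do not reach the Gaussian quantile.

The classical way to compare a whole random walk with Brownian motion is the Komlós–Major–Tusnády (KMT) coupling [9]. Its error $O(\log n)$ cannot be improved for any non-Gaussian law. The main extensions are as follows.

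- Einmahl [10] treated $\mathbb R^d$ with an extra logarithm, which Zaitsev [11] removed. For isotropic vectors bounded by $\beta$, Zaitsev's bound has order $\beta d^{21/4+\epsilon}\log n$.
- For the endpoint alone, the error is $\beta\sqrt d$ up to logarithms [12, 13]. The high-dimensional path coupling derived from this in [14] loses a power of $n$.
- Ye and Austern [15] give a computable, empirical bound of order $\log^2 n$ for scalar i.i.d. data.

These path couplings use the law of the data, so the statistician cannot compute the Brownian motion.

### New results

Throughout, $n\ge2$, $0<\delta\le1/2$ and $\ell=\log(n/\delta)$. Constants $c,C$, and those hidden in $\lesssim$, are absolute. We write $|\cdot|$ for the Euclidean norm.

**Theorem 1 (distribution-free KMT).** For each $n,d,\delta$ there is a randomized algorithm that maps vectors $X_1,\dots,X_n$ in the unit ball of $\mathbb R^d$ to a continuous path $B$, with these properties.

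(a) If $(X_t)$ is adapted and $\mathbb E[X_t\mid\mathcal F_{t-1}]=0$ for all $t$, then $B$ is a standard Brownian motion.

(b) If the $X_t$ are i.i.d. and centered with covariance $\Sigma\succ0$, and $\beta=\lambda_{\min}(\Sigma)^{-1/2}$, then with probability at least $1-\delta$,
$$\max_{t\le n}\Big|\Sigma^{-1/2}\sum_{i\le t}X_i-B_t\Big|\le C\beta d\,\ell .$$

Thus every test designed for Brownian motion can be run on bounded martingale data with exactly its nominal size. For $d=1$, part (b) reads $\max_t|\sum_{i\le t}X_i-\sigma B_t|\le C\ell$, uniformly over all centered laws on $[-1,1]$.

**Theorem 2 (KMT with optimal dimension dependence).** Let $Y_t$ be i.i.d. and centered, with covariance $I_d$ and $|Y_t|\le\beta$. For each $n,\delta$ there is a coupling with a standard Brownian motion $B$ such that, with probability at least $1-\delta$,
$$\max_{t\le n}\Big|\sum_{i\le t}Y_i-B_t\Big|\le C\beta\sqrt d\,\ell .$$

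Both dimension factors are necessary. In particular, the extra $\sqrt d$ in Theorem 1 is the price of property (a).

**Proposition 3.** Let $\beta^2\ge d$. Let the $X_t$ be i.i.d., equal to each of $\pm e_1,\dots,\pm e_d$ with probability $1/(2\beta^2)$, and to $0$ otherwise. Put $Y_t=\beta X_t$. With probability at least $1/2$, the error $\max_{t\le n}|\sum_{i\le t}Y_i-B_t|$ is

(i) at least $c\beta\sqrt d$ for every coupling, if $n\ge\beta^2$;

(ii) at least $c\beta d$ for every algorithm satisfying Theorem 1(a), if $n\ge\beta^2d$.

We now let the mean be unknown. Write $\bar X_t$ and $\hat V_t$ for the empirical mean and covariance of $X_1,\dots,X_t$.

**Theorem 4 (empirical strong approximation).** There are statistics $\hat\Delta_t=\hat\Delta_t(X_1,\dots,X_t)$ with the following properties for data in the unit ball of $\mathbb R^d$.

(a) If $\mathbb E[X_t\mid\mathcal F_{t-1}]=\mu$ for all $t$, then on an enlarged probability space there is a standard Brownian motion $B$ with
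$$\mathbb P\big(|t(\bar X_t-\mu)-\hat V_t^{1/2}B_t|\le\hat\Delta_t\ \text{ for all }t\le n\big)\ge1-\delta .$$

(b) If the data are i.i.d. with covariance $\Sigma\succeq\beta^{-2}I$, then $\max_{t\le n}\hat\Delta_t\le C\beta^5\ell$ with probability at least $1-\delta$.

Any Brownian boundary therefore gives a valid empirical confidence sequence. For the problem of [1] we get the following, where $\hat\sigma_t^2$ is the empirical variance.

**Corollary 5.** Let $g_t\in[0,\infty]$ satisfy $\mathbb P(|B_t|\le g_t\ \forall t\le n)\ge1-\alpha$ for a scalar Brownian motion. There are statistics $\rho_t(X_1,\dots,X_t)$ such that
$$\mathbb P(|\hat\sigma_t^2-\sigma^2|\le\rho_t\ \forall t\le n)\ge1-\alpha-\delta$$
whenever $X_t\in[0,1]$ has constant conditional mean $\mu$ and variance $\sigma^2$. For i.i.d. data with $\kappa^2=\operatorname{Var}[(X-\mu)^2]>0$, with probability at least $1-\delta$,
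$$\rho_t\le(\kappa g_t+C_\kappa\ell)/t\quad\text{for all }t\le n .$$

At a fixed time, with $\delta=1/n$, this gives the radius $\kappa z_{1-\alpha/2}/\sqrt n+O(\log n/n)$. The leading term in [1] is $\kappa\sqrt{2\log(2/\alpha)/n}$.

**Theorem 6 (infinite dimension).** Fix $\alpha\in(0,1)$.

(a) In every separable Banach space there are randomized empirical radii $r_n$ such that $\mathbb P(\|\bar X_n-\mu\|\le r_n)\ge1-\alpha$ for all data in the unit ball with constant conditional mean $\mu$. If the data are i.i.d. and $\sqrt n(\bar X_n-\mu)\Rightarrow G$, then $\sqrt n\,r_n$ converges in probability to the $(1-\alpha)$-quantile of $\|G\|$.

(b) The same holds for the empirical covariance operator, in operator or Hilbert–Schmidt norm, of data in the unit ball of a separable Hilbert space. Coverage requires only constant conditional mean and covariance. The limit holds for every i.i.d. law, with $G$ the Gaussian limit of $\sqrt n(\hat V_n-\Sigma)$.

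No valid radius can have a smaller limit, by the definition of the quantile.

**Scope.** We treat bounded data, and our couplings depend on $\delta$. The theorems of [9, 11] allow exponential tails and give one coupling for all $\delta$. We do not optimize constants or computation.

**Method.** We insert the observations one at a time, last to first, at the front of a Brownian path. Each insertion changes the law of the path by a density that is exactly affine in the observation, so it averages out. Replacing summands one at a time is Lindeberg's idea, used for transport bounds in [12]. Affine tilts come from testing by betting [16] and localization schemes [17], and [6] inverts a scalar betting recursion backwards to obtain p-values. The new ingredients are an insertion map on paths, built by time inversion, and a self-bounding estimate of the accumulated error.

## 2. Standard tools

**(T1)** (Pinelis [18, Theorem 3.2], in the form used in [1, Appendix D].) Let $\xi_i$ be Hilbert-valued martingale differences with $|\xi_i|\le a$. With probability at least $1-2e^{-z}$, for all $k$,
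$$\Big|\sum_{i\le k}\xi_i\Big|\le az+a^{-1}\sum_{i\le k}\mathbb E_{i-1}|\xi_i|^2 .$$
In particular, a sum of $t$ differences bounded by $2$ has norm at most $4\sqrt{tz}$ with that probability.

**(T2)** (Gaussian concentration [19].) Let $W$ be a Brownian motion and $F$ a measurable seminorm on paths with $F(f)^2\le v\int|f'|^2$. Then $F(W)^2\le2\mathbb EF(W)^2+4vz$ with probability at least $1-e^{-z}$.

**(T3)** (Talagrand's inequality [19].) Let $V$ be a sum of independent centered Hilbert-valued vectors of norm at most $a$, with $\sup_{|f|=1}\operatorname{Var}\langle f,V\rangle\le v$. Then $|V|\lesssim\mathbb E|V|+\sqrt{vz}+az$ with probability at least $1-e^{-z}$.

Call an event *rare* if its probability is at most $e^{-C_*\ell}$. The absolute constant $C_*$ is fixed first, large enough that the $O(n^3)$ rare events in each proof have total probability at most $\delta/4$. For example, (T2) gives $\sup_{r\le s}|W_r|\lesssim\sqrt{sd\ell}$ outside a rare event.

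## 3. Inserting one observation

Let $w$ be a standard Brownian motion on $[0,\infty)$, and let $x\in\mathbb R^d$. For $s\in(0,1]$ put
$$b_s=s\,w_{1/s-1},\qquad \eta_s=b_s+\int_0^s\frac{b_r}{1-r}\,dr,$$
with $b_0=\eta_0=0$. A covariance computation shows that $b$ is a standard Brownian bridge. Hence $\eta$ is a standard Brownian motion on $[0,1]$.

Let $\tau(z)\le1$ be a capped hitting time such that $|\langle x,z_s\rangle|\le1/2$ for $s\le\tau(z)$. Define $Z$ by
$$Z_s=\eta_s+x\int_0^{s\wedge\tau(Z)}\frac{dr}{1+\langle x,Z_r\rangle}.\tag{1}$$
Up to time $\tau$ this is an ordinary differential equation for $Z-\eta$ with a Lipschitz right side. So it has a unique solution for every continuous $\eta$.

**Lemma 7.** The law of $Z$ has density $1+\langle x,z_{\tau(z)}\rangle$ with respect to Wiener measure on $[0,1]$.

*Proof.* Under Wiener measure, $1+\langle x,z_{s\wedge\tau}\rangle$ is a martingale with values in $[1/2,3/2]$. By Girsanov's theorem, under the stated density the coordinate process solves (1) for some Brownian motion $\eta$. The solution is a function of $\eta$, so the two laws agree. ∎

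Define a path $\mathcal J(Z)$ by $\mathcal J(Z)_u=uZ_{1/u}$ for $u\ge1$. On $[0,1]$, join $0$ to $Z_1$ by an independent Brownian bridge. By time inversion, $\mathcal J$ maps a Brownian motion on $[0,1]$ to a Brownian motion on $[0,\infty)$.

The new path should resemble a step $x$ followed by $w$. Its error at time $u$ is
$$\varepsilon(u)=\mathcal J(Z)_u-w_{u-1}-x .$$

**Lemma 8.** Let $u\ge2$ and $s=1/u$, and suppose $\tau(Z)\ge s$. Write $\operatorname{av}$ for the average over $r\in[0,s]$, and set
$$y_r=\langle x,Z_r\rangle,\quad \bar b=\operatorname{av}b_r,\quad q^2=\operatorname{av}\langle x,b_r\rangle^2,\quad h=-\operatorname{av}\frac{y_r}{1+y_r}.$$
Then
$$|\varepsilon(u)-\bar b-xh|\le2s\operatorname{av}|b_r|,\qquad |h|\le2\sup_{r\le s}|y_r|,$$
$$|h|\le4(q+s|x|^2),\qquad |h+\langle x,\bar b\rangle|\le6(q^2+s|x|^2+s).$$

*Proof.* By (1),
$$\varepsilon(u)=\frac{Z_s-b_s-sx}{s}=\operatorname{av}\frac{b_r}{1-r}+xh.$$
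Since $s\le1/2$ and $|y_r|\le1/2$, the first two bounds follow.

Equation (1) also gives $|y_r-\langle x,b_r\rangle|\le\rho:=2s(q+|x|^2)$ for $r\le s$. Hence $|h|\le2(q+\rho)$, which implies the third bound.

Finally, $|y_r|\le|\langle x,b_r\rangle|+\min(\rho,1/2)$, so $\operatorname{av}y_r^2\le2q^2+\rho$. Therefore
$$|h+\langle x,\bar b\rangle|=\Big|\operatorname{av}\Big(\frac{y_r^2}{1+y_r}+\langle x,b_r\rangle-y_r\Big)\Big|\le4q^2+3\rho.$$
The last bound follows from $2q\le1+q^2$. ∎

So $\varepsilon(u)$ equals $(I-xx^\top)\bar b$ up to terms of order $1/u$. This leading term has order $u^{-1/2}$, and it has mean zero when $x$ is isotropic. The logarithm in our theorems comes from $\sum_u1/u$.

## 4. The two couplings

Start from a Brownian motion $W^n$ independent of the data. For $t=n,n-1,\dots,1$, solve (1) with $(w,x,\tau)=(W^t,x_t,\tau_t)$. Call the solution $Z^t$ and set $W^{t-1}=\mathcal J(Z^t)$. The output is $B=W^0$. It remains to specify $x_t$ and $\tau_t$.

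### Case U: unknown law (Theorem 1)

The *epochs* are the integer intervals $(m,2m]$ with $m=2^k$, $k\ge0$. Let $\hat\Sigma_m=m^{-1}\sum_{i\le m}X_iX_i^\top$. Set $A_1=0$, and for $t\in(m,2m]$ set
$$A_t=\begin{cases}\hat\Sigma_m^{-1/2}&\text{if }\lambda_{\min}(\hat\Sigma_m)\ge C_0d\ell/m,\\ 0&\text{otherwise,}\end{cases}$$
where $C_0$ is a large absolute constant. Take
$$x_t=A_tX_t,\qquad\tau_t(z)=1\wedge\inf\{s:|A_tz_s|\ge1/2\}.$$
This rule is admissible because $|X_t|\le1$. It does not depend on $X_t$.

**Proof of Theorem 1(a).** We show by downward induction that
$$W^t\text{ is a Brownian motion independent of }\mathcal F_t.\tag{2}$$
This holds for $t=n$. Suppose it holds for $t$. By Lemma 7, the conditional density of $Z^t$ given $\mathcal F_t$ is
$$1+\langle X_t,A_tz_{\tau_t(z)}\rangle.$$
Its expectation given $\mathcal F_{t-1}$ is $1$. So $Z^t$, and hence $W^{t-1}$, is a Brownian motion independent of $\mathcal F_{t-1}$. ∎

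This proof works for any predictable symmetric matrices $A_t$. It also shows the following.

**(P)** The conditional law of $B$ given $\mathcal F_t$ is computed from $X_1,\dots,X_t$ by starting the recursion at time $t$ from a fresh Brownian motion.

Now suppose that the data are i.i.d. Put
$$Y_t=\Sigma^{-1/2}X_t,\qquad E_m=m^{-1}\sum_{i\le m}Y_iY_i^\top-I.$$
Then $|Y_t|\le\beta$ and $d\le\beta^2$.

For the analysis, replace $A_t$ by $0$ on $(m,2m]$ unless $m\ge\beta^2d\ell$ and $\|E_m\|_{\rm HS}\le1/2$. The modified matrices are predictable, so (2) still holds. Write $x_t=M_tY_t$ with $M_t=A_t\Sigma^{1/2}$. Either $M_t=0$ or $M_t^\top M_t=(I+E_m)^{-1}$. Thus $\|M_t\|\le\sqrt2$ and $\|A_t\|\le\sqrt2\beta$ always.

**Lemma 9.** Outside rare events, the modification changes no $A_t$, and
$$\sum_{t\le n}\|I-M_tM_t^\top\|^2\lesssim\beta^2d\ell,\qquad\max_{T\le n}\Big|\sum_{t\le T}(x_t-Y_t)\Big|\lesssim\beta d\ell .$$

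*Proof.* Put $\theta=\beta^2d\ell/m$. We have $\|YY^\top-I\|_{\rm HS}\le2\beta^2$ and $\mathbb E|Y|^4\le\beta^2d$. So (T1) gives $\|E_m\|_{\rm HS}\le C(\sqrt\theta+\theta)$ for all $m$, outside rare events. Also $|\beta^2\lambda_{\min}(\hat\Sigma_m)-1|\le\|E_m\|$.

If the eigenvalue test is passed, then $C_0\theta\le1+C(\sqrt\theta+\theta)$. For large $C_0$ this forces $\theta\le2/C_0$, and then $\|E_m\|_{\rm HS}\le1/2$. So the modification changes nothing. Conversely, the test is passed whenever $\theta\le1/(2C_0)$. Hence $M_t=0$ for only $O(\beta^2d\ell)$ values of $t$.

On the other epochs, $\|I-MM^\top\|\le2\|E_m\|$. Let $(\hat r_i,\hat v_i)$ and $(r_j,v_j)$ be the eigenpairs of $\hat\Sigma_m^{1/2}$ and $\Sigma^{1/2}$. In these two bases, $M-I$ and $M-M^{-\top}$ have entries
$$(r_j/\hat r_i-1)\langle\hat v_i,v_j\rangle\quad\text{and}\quad(r_j/\hat r_i-\hat r_i/r_j)\langle\hat v_i,v_j\rangle .$$
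Since $|a-1|\le|a-1/a|$ for $a>0$, and $M-M^{-\top}=-ME_m$, we get $\|M-I\|_{\rm HS}\le\sqrt2\|E_m\|_{\rm HS}$.

Apply (T3) to the vector $V=(2^{k/2}E_{2^k})_k$, indexed by $\beta^2d\ell\le2^k\le n$. It is a sum over $i$ of independent vectors of norm at most $3\beta/\sqrt\ell$, and $\mathbb E|V|^2\lesssim\beta^2d\ell$. For a unit vector $f=(f_k)$ put $F_i=\sum_{k:2^k\ge i}2^{-k/2}f_k$. Then
$$\operatorname{Var}\langle f,V\rangle\le\sum_i\mathbb E(Y^\top F_iY)^2\le\beta^2\sum_i\|F_i\|_{\rm HS}^2=\beta^2\sum_{j,k}2^{-|j-k|/2}\langle f_j,f_k\rangle\le6\beta^2 .$$
So $|V|^2\lesssim\beta^2d\ell$ outside a rare event.

This proves the first bound. It also gives $\sum_t\|M_t-I\|_{\rm HS}^2\lesssim\beta^2d^2\ell$. The second bound now follows from (T1) with $a=3\beta d$. ∎

### Case K: known law (Theorem 2)

We use the following notation for both cases:
$$D=\sqrt d\ \text{ in Case K},\qquad D=d\ \text{ in Case U},\qquad L=\lceil C_1\beta^2\ell D^2/d\rceil,$$
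where $C_1$ is a large absolute constant.

In Case K take $M_t=I$, $x_t=Y_t$ and
$$\tau_t(z)=L^{-1}\wedge\inf\{s:|\langle Y_t,z_s\rangle|\ge1/2\}.$$
Suppose (2) holds at time $t$. Then $Z^t$ has density
$$1+\mathbb E_Y\langle Y,z_\tau\rangle=1+\mathbb E_Y\langle Y,z_\tau-z_{1/L}\rangle.$$
By the strong Markov property, the last term has $L^1$ norm under Wiener measure at most
$$\beta L^{-1/2}\,\mathbb P(\tau<1/L)\le2e^{-L/(8\beta^2)}.$$
By maximal coupling with fresh randomness, we can therefore change $Z^t$ on a rare event so that it becomes exactly Brownian. We make this correction before applying $\mathcal J$. Then (2) holds for all $t$. Below, $Z^t$ denotes the uncorrected solution.

## 5. The accumulated error

Theorem 2 follows from the next proposition. Together with Lemma 9, so does Theorem 1(b).

**Proposition 10.** In both cases, outside $O(n^3)$ rare events,
$$\max_{T\le n}\Big|W^0_T-\sum_{t\le T}x_t\Big|\lesssim\beta D\ell.$$

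*Proof.* Let $H_T=\sum_{t\le T}x_t$ for $T\le n$, and $H_T=H_n+W^n_{T-n}$ for $n\le T\le2n$. For integers $0\le t\le n$ and $t\le T\le2n$, define
$$R(t,T)=W^t_{T-t}-(H_T-H_t).$$
Then $R(n,\cdot)=0$. Let $\varepsilon_t$ be the error of step $t$. Outside the rare corrections of Case K,
$$R(t-1,T)-R(t,T)=\varepsilon_t(T-t+1).\tag{3}$$

Write $\bar{\mathbb E}$ for integration over $Y_t$ with $W^t$ and $M_t$ held fixed. By (2), this is the conditional expectation given those variables.

Define a norm $N$ by $N(y)=(\beta^{-2}\mathbb E\langle Y,y\rangle^4)^{1/4}$ in Case K and $N(y)=|y|$ in Case U. For a standard Gaussian vector $G$, we have in both cases
$$N(y)\le|y|,\quad\mathbb EN(G)^2\le2D,\quad(\bar{\mathbb E}\langle x_t,y\rangle^4)^{1/2}\le2\beta N(y)^2,\quad\bar{\mathbb E}|x_t|^4\le4\beta^2d.\tag{4}$$
In Case K the second bound follows from $\mathbb EN(G)^4=3\beta^{-2}\mathbb E|Y|^4\le3d$.

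Let $\nu$ be either $N$ or $|\cdot|$, and put $d_\nu=D$ or $d$ respectively. Define
$$Q_u^\nu(w)=u\int_0^{1/u}\nu(b_r)^2\,dr=u\int_u^\infty\nu(w_{v-1})^2v^{-4}\,dv .$$
We omit the superscript for the Euclidean norm.

**Step 1: Gaussian estimates.** Write $\Theta_jw=w_{j+\cdot}-w_j$. We claim that, outside rare events, for all $t\le n$ and all integers $1\le u,J\le2n$,
$$Q_u^\nu(W^t)\lesssim\frac{d_\nu+\ell}{u},\tag{5}$$
$$\sum_{u=1}^JQ_u^\nu(\Theta_{J-u}W^t)\lesssim d_\nu\ell.\tag{6}$$

Both left sides are squared seminorms of the Brownian motion $W^t$. We have $\mathbb EQ^\nu_u(W^t)\le d_\nu/u$ and $Q^\nu_u(f)\le(2u)^{-1}\int|f'|^2$. So (5) follows from (T2).

The mean in (6) is $O(d_\nu\ell)$. For the other hypothesis of (T2), extend $f'$ by zero and let $\Phi(v)=v^{-1}\int_{J-v}^{J+v}|f'|$. If $1\le u\le v$, then $|(\Theta_{J-u}f)_{v-1}|\le v\Phi(v)$. By Hardy's inequality,
$$\sum_{u=1}^JQ_u^\nu(\Theta_{J-u}f)\le\int_1^\infty\Phi(v)^2v^{-2}\sum_{u\le v}u\;dv\le\int_0^\infty\Phi^2\le8\int|f'|^2 .$$
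So (6) also follows from (T2).

Outside further rare events, each $W^t$ oscillates by $O(\sqrt{d\ell})$ on every unit interval in $[0,2n]$, and
$$|R(t,T)|\lesssim\beta D\ell\quad\text{whenever }T-t\le L.\tag{7}$$
Indeed, the Brownian terms in (7) are $O(\sqrt{Ld\ell})$. A sum of at most $L$ consecutive $x_i$ is bounded by (T1) with $a=2\beta D$.

**Step 2: one step.** For $L<u\le2n$, let $\mathcal A_{t,u}$ be the event that
$$\tau_t(Z^t)\ge1/u\quad\text{and}\quad\sup_{r\le1/u}|\langle x_t,Z_r^t\rangle|\le\tfrac12\sqrt{L/u}.$$
Given $\mathcal F_t$, the density of $Z^t$ is at most $3/2$. So, except with probability $n^{-2}e^{-C_*\ell}$, the following holds for all $r\le1/u$:

- in Case K, $|\langle x_t,Z_r^t\rangle|\lesssim\beta\sqrt{\ell/u}$;
- in Case U, $|A_tZ_r^t|\lesssim\beta\sqrt{d\ell/u}$.

For large $C_1$ these bounds imply $\mathcal A_{t,u}$. By Markov's inequality, outside rare events all $\mathcal A_{t,u}$ hold and $\bar{\mathbb E}\mathbf 1_{\mathcal A_{t,u}^c}\le n^{-2}$.

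Let $h_{t,u}$ be the quantity $h$ of Lemma 8 on $\mathcal A_{t,u}$, and zero otherwise. Put
$$\xi_{t,u}=x_th_{t,u}-\bar{\mathbb E}[x_th_{t,u}].$$
Lemma 8, (4) and $u\ge\beta^2$ give
$$|\xi_{t,u}|\le3\beta\sqrt{L/u},\qquad\bar{\mathbb E}|\xi_{t,u}|^2\lesssim\beta^2\big(Q_u(W^t)+d/u\big).\tag{8}$$

Next let $\varphi=h_{t,u}+\langle x_t,\bar b\rangle$, so that
$$\bar b+\bar{\mathbb E}[x_th_{t,u}]=(I-M_tM_t^\top)\bar b+\bar{\mathbb E}[x_t\varphi].$$
Since $\bar{\mathbb E}x_tx_t^\top\preceq2I$, Cauchy–Schwarz in each direction gives $|\bar{\mathbb E}[x_t\varphi]|\le(2\bar{\mathbb E}\varphi^2)^{1/2}$. Off $\mathcal A_{t,u}$ we have $|\varphi|\le q\le q^2+1$. So Lemma 8 gives
$$|\varphi|\le6\big(q^2+(|x_t|^2+1)/u\big)+\mathbf 1_{\mathcal A_{t,u}^c}.$$
By Minkowski's inequality and (4), $(\bar{\mathbb E}q^4)^{1/2}\le2\beta Q^N_u(W^t)$. Hence, outside rare events,
$$|\varepsilon_t(u)-\xi_{t,u}|\lesssim\beta Q_u^N(W^t)+\frac{\beta\sqrt d}{u}+\frac1n+\Big(\|I-M_tM_t^\top\|+\frac1u\Big)Q_u(W^t)^{1/2}.\tag{9}$$

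**Step 3: summing the steps.** Fix $T$ and put $t_1=\min(n,T-L)$. For $1\le t_0\le t_1$, write $u=T-t+1$ and
$$\Omega^\nu=\sum_{t=t_0}^{t_1}Q_u^\nu(W^t).$$

In Case K regard $\{1,\dots,n\}$ as a single epoch. Consider an epoch $(j,j']$, truncated at $n$. Let $\mathcal G_t$ be generated by $Y_1,\dots,Y_j$, by $W^{j'}$, and by the observations and auxiliary randomness of steps $t+1,\dots,j'$. Then $W^t$ and $M_t$ are $\mathcal G_t$-measurable. By (2) at time $j'$, $Y_t$ is independent of $\mathcal G_t$. So within an epoch the $\xi_{t,u}$, read in decreasing order of $t$, are martingale differences with conditional expectation $\bar{\mathbb E}$.

Apply (T1) with $a=3\beta D$, using (8) and $d\le D^2$. Outside a rare event, the sum of the $\xi_{t,u}$ over the part of an epoch lying in $[t_0,t_1]$ has norm
$$\lesssim\beta D\ell+\beta\,\Omega/D .$$
This handles Case K. In Case U it handles the at most two epochs $(m,2m]$ with $m<T<4m$.

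On each earlier epoch, $u\ge T/2$. The $\xi_{t,u}$ vanish there unless $m\ge\beta^2d\ell\gtrsim L$. So by (8) we may use (T1) with $a=C\beta d\sqrt{m/T}$. By (5) and (8), the conditional second moments sum to $O(\beta^2d\ell m/T)$. The epoch therefore contributes $O(\beta d\ell\sqrt{m/T})$. These contributions form a geometric series with sum $O(\beta D\ell)$.

Now sum (9) over $t$. The term containing $I-M_tM_t^\top$ vanishes in Case K. In Case U, Cauchy–Schwarz and Lemma 9 bound its sum by
$$C\beta\sqrt{d\ell\,\Omega}\lesssim\beta(D\ell+\Omega^N).$$
Also $\sum_tQ_u(W^t)^{1/2}/u\lesssim\sqrt\Omega\le D+\Omega/D$. Finally, $R(t_1,T)$ is either zero or bounded by (7). Thus (3) yields, outside rare events and for all $t_0$ and $T$ as above,
$$|R(t_0-1,T)|\lesssim\beta\big(D\ell+\Omega^N+\Omega/D\big).\tag{10}$$

**Step 4: self-bounding.** The rest of the proof is deterministic. Using (5) in (10) would lose a logarithm. We avoid this by showing that the paths $W^t$ are close to shifts of one path, so that (6) applies.

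Let $\Delta=K\beta D\ell$, with $K$ large. No implicit constant below depends on $K$. We prove $|R(t,\cdot)|\le\Delta$ by downward induction on $t$. It holds for $t=n$. Assume it for all $t\ge t_0$, and fix $T$. By (7), we may suppose that $t_0\le t_1$.

For $t_0\le t\le n$ and an integer $0\le j\le n$,
$$W^t_j-(\Theta_{t-t_0}W^{t_0})_j=R(t,t+j)-R(t_0,t+j)+R(t_0,t).$$
With the oscillation bound, the two paths differ by at most $4\Delta$ on all of $[0,n]$. Split the integral defining $Q^\nu_u$ at $v=n$, and apply (5) to the part beyond $n$. This gives
$$Q_u^\nu(W^t)\lesssim Q_u^\nu(\Theta_{t-t_0}W^{t_0})+\frac{\Delta^2}{u^2}+\frac{d_\nu+\ell}{n}.\tag{11}$$
For $u>n$, (11) follows directly from (5).

Put $L'=K^2\beta^2D\ell$. For the terms of $\Omega^\nu$ with $u>L'$, use (11) and then (6) with $J=T-t_0+1$. Their sum is
$$\lesssim d_\nu\ell+\Delta^2/L'\lesssim d_\nu\ell.$$
For the terms with $L<u\le L'$, use (5). Over this range, $\sum1/u\le\min\{\log(2n),\log(K^2D)\}$. So their sum is
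$$\lesssim d_\nu\ell+\ell\log(K^2D).$$
Since $d_\nu\ge D$, we conclude that $\Omega^\nu\lesssim d_\nu\ell\log K$. As $d/D\le D$, (10) gives
$$|R(t_0-1,T)|\le C\beta D\ell\log K\le\Delta$$
when $K$ is a large absolute constant. This completes the induction. ∎

**Remark (infinite horizon).** Apply Theorem 1 to consecutive blocks of lengths $n_0=\lceil1/\delta\rceil$ and $n_{j+1}=n_j^2$, with error probabilities $1/(2n_j)$. By (2), the outputs concatenate to an exact Brownian motion on $[0,\infty)$. The block error bounds grow geometrically. So for i.i.d. data the error is at most $C\beta d\log(t/\delta)$ for all $t\ge1$, with probability at least $1-\delta$.

## 6. Proof of Proposition 3

(i) The sum $\sum_{i\le n}Y_i$ lies in $\beta\mathbb Z^d$. For $n\ge\beta^2$, the law of $B_n/\beta$ modulo $\mathbb Z^d$ has density at most $C^d$. A ball of radius $c\sqrt d$ has volume at most $(c\sqrt{2\pi e})^d$. Take $c$ small.

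(ii) Fix a history $x_{<t}$ of positive probability and a Borel set $\mathcal S$ of paths. For $|x|\le1$, let $\phi(x)$ be the probability that $B\in\mathcal S$ when the input is $x_{<t}$, then $x$, then i.i.d. copies of $X_1$.

By property (a), changing the law of $X_t$ after this history to any other centered law leaves $\mathbb P(B\in\mathcal S)$ unchanged. So $\phi$ has the same integral under all centered laws on the ball. Using laws with two and three atoms shows that $\phi$ is affine.

This holds for every $\mathcal S$, and $\phi\ge0$ on the ball. Hence the conditional law of $B$ given $(x_{<t},x)$ has density $1+\langle\lambda(B),x\rangle$, with $|\lambda|\le1$, relative to its law given $x_{<t}$. Relative entropy is at most the $\chi^2$ divergence, so
$$I(X_t;B\mid X_{<t})\le\sup_{|\lambda|\le1}\mathbb E\langle\lambda,X_t\rangle^2=\beta^{-2}.$$
For $m=\lfloor\beta^2d\rfloor$, the chain rule gives $I(X_1,\dots,X_m;B)\le d$.

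If $B$ were independent of the data, the event $|B_m-\sum_{i\le m}Y_i|\le c\sqrt{md}$ would have probability at most $(c\sqrt e)^d$. By data processing, its true probability is at most
$$\frac{d+\log2}{d\log(1/(c\sqrt e))}.$$
This is at most $1/2$ for small $c$. ∎

## 7. Proofs of Theorem 4 and Corollary 5

We maximize over plausible means, as in [20], and change measure by the empirical-likelihood tilt [21].

**Construction.** Let $\gamma=\delta/(8n)$, and let $\mathcal N$ be a $\gamma$-net in the unit ball with at most $(3/\gamma)^d$ points. Choose large absolute constants $C_2$ and then $C_3$, and put $\delta_0=e^{-C_3d\ell}$.

For $m\in\mathcal N$, feed $(X_i-m)/2$, $i\le t$, to the algorithm with parameters $(n,d,\delta_0)$. Let $\pi_t^m$ be the law of $B_t$ computed as in (P). Let $r_t(m)$ be the $(1-\gamma)$-quantile under $\pi_t^m$ of
$$|t(\bar X_t-m)-\hat V_t^{1/2}B_t|.$$
Let $\mathcal M_t$ be the set of $m\in\mathcal N$ such that
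$$|\bar X_t-m|\le C_2\sqrt{\ell/t},\qquad\sup_{|\lambda|\le1/4}\prod_{i\le t}(1+\langle\lambda,X_i-m\rangle)\le e^{C_2d\ell}.\tag{12}$$
With $\max\emptyset=0$, define
$$\hat\Delta_t=\min\Big\{1+\max_{m\in\mathcal M_t}r_t(m),\ \ 2t+C_2\sqrt{td\ell}\Big\}.\tag{13}$$

**Proof of (a).** Choose $m\in\mathcal N$ with $|m-\mu|\le\gamma$. At each time, independently with probability $\gamma$, replace $X_t-m$ by $(1-\gamma)(m-\mu)/\gamma$. The resulting sequence $X'_t$ is a martingale difference sequence bounded by $2$. Let $B$ be the output for $X'/2$. It is exactly Brownian by Theorem 1(a).

With probability at least $1-n\gamma$, no replacement occurs. By (P), the probability that no replacement occurs and some quantile $r_t(m)$ is exceeded is at most $n\gamma$.

Outside rare events, (12) holds for all $t$ with $X_i'$ in place of $X_i-m$. The first condition follows from (T1). For the second, each product has mean one, and its logarithm is $4n$-Lipschitz in $\lambda$. So it suffices to apply Markov's inequality on a $1/(4n)$-net.

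Since $t|m-\mu|\le1$, the first entry of (13) is a valid bound. So is the second, because $\|\hat V_t\|\le1$ and $|B_t|\le C_2\sqrt{td\ell}$ outside a rare event. ∎

**Proof of (b).** Note that $d\le\beta^2$, since $\operatorname{tr}\Sigma\le1$. For $t\le C\beta^4\ell$, the second entry of (13) suffices. So let $t>C\beta^4\ell$, with $C$ large.

By (T1), $|\bar X_t-\mu|+\|\hat V_t-\Sigma\|\lesssim\sqrt{\ell/t}$ outside rare events. Thus only points $m$ with $|m-\mu|\lesssim\sqrt{\ell/t}$ can lie in $\mathcal M_t$. Fix such an $m$, and let $P$ be the law of $X_1$.

For $|\lambda|\le1/4$,
$$\mathbb E\log(1+\langle\lambda,X-m\rangle)\le|\lambda||m-\mu|-\frac{|\lambda|^2}{4\beta^2}.$$
So the maximizer $\lambda_*$ of the left side satisfies $|\lambda_*|\le4\beta^2|m-\mu|<1/4$. Its first-order condition shows that
$$dP_m=\frac{dP}{1+\langle\lambda_*,x-m\rangle}$$
is a probability measure with mean $m$. Its covariance satisfies $\Sigma_m\succeq\frac23\Sigma$ and $\|\Sigma_m-\Sigma\|\lesssim\beta^2\sqrt{\ell/t}$.

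Apply Theorem 1(b) under $P_m$, followed by Markov's inequality. Except with $P_m$-probability $\delta_0/\gamma$, the law $\pi_t^m$ gives mass at least $1-\gamma$ to
$$|B_t-\Sigma_m^{-1/2}t(\bar X_t-m)|\lesssim\beta d^2\ell.\tag{14}$$
On $\{m\in\mathcal M_t\}$, the likelihood ratio $dP^{\otimes t}/dP_m^{\otimes t}$ is at most $e^{C_2d\ell}$, by (12). So under $P$, the probability of an exception for some such $t$ and $m\in\mathcal M_t$ is at most
$$n|\mathcal N|e^{C_2d\ell}\delta_0/\gamma\le\delta/2.$$

Finally, the standard inequality $\|S^{1/2}-S'^{1/2}\|\le\|S-S'\|/\lambda_{\min}(S)^{1/2}$ gives
$$\|I-\hat V_t^{1/2}\Sigma_m^{-1/2}\|\lesssim\beta^4\sqrt{\ell/t}.$$
With (12) and (14), this yields $r_t(m)\lesssim\beta d^2\ell+\beta^4\ell\lesssim\beta^5\ell$. ∎

**Proof of Corollary 5.** At a cost of $\delta/4$ in coverage, replace $g_t$ by $g_t\wedge C\sqrt{t\ell}$. For each $m\in\{0,1/n,\dots,1\}$, apply Theorem 4 to $(X_i-m)^2$, with error probability $\delta/(4n+4)$. These variables have conditional mean $\sigma^2+(\mu-m)^2$ and empirical mean $\hat\sigma_t^2+(\bar X_t-m)^2$. Let $\hat\kappa_t(m)$ be their empirical standard deviation. Set
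$$t\rho_t=C'\ell+\max_{m:\,|m-\bar X_t|\le C\sqrt{\ell/t}}\big(\hat\kappa_t(m)g_t+\hat\Delta_t(m)\big).$$
By (T1), the grid point nearest to $\mu$ belongs to every one of these maxima, outside rare events. For this point, both squared shifts are $O(\ell/t)$. Theorem 4(a) now gives coverage.

For i.i.d. data, outside rare events, every $m$ in the maximum satisfies
$$|m-\mu|\lesssim\sqrt{\ell/t},\qquad|\hat\kappa_t(m)-\kappa|\lesssim\kappa^{-1}\sqrt{\ell/t}.$$
If $t\ge C\ell/\kappa^2$, then $\operatorname{Var}[(X-m)^2]\ge\kappa^2/4$. Theorem 4(b) and a union bound over the grid then give $\hat\Delta_t(m)\le C_\kappa\ell$. For smaller $t$, the same bound follows from (13). ∎

## 8. Proof of Theorem 6

Reserve about $n^{1/4}$ initial observations as a pilot sample, leaving an even number. Dropping the pilot moves the empirical mean by a known $O(n^{-3/4})$, which we add to the radius. From now on $n$ is the number of remaining observations. Coverage statements are conditional on the pilot. For small $n$ we use a trivial radius. Put $\delta_n=\alpha/(8\log n)$.

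We prove a slightly stronger form of (a). The coverage is $1-\alpha+\delta_n$, and the error is measured in any pilot-dependent seminorm $p_n\le\|\cdot\|$. For the limit, we assume that $p_n$ converges to a fixed seminorm $p$, uniformly on the unit ball and in probability.

**Reduction to finitely many coordinates.** Choose increasing finite-dimensional subspaces $\mathcal V_n$ with dense union. Let them grow slowly enough that there are $k\le\log n$ functionals $f=(f_1,\dots,f_k)$, of norm at most one, with $|f(v)|_\infty\ge\|v\|/2$ on $\mathcal V_n$. Write $[y]=\operatorname{dist}(y,\mathcal V_n)$ and
$$\psi(z)=\inf_{v\in\mathcal V_n}\{p_n(v)+2|z-f(v)|_\infty\}.$$
Then $\psi$ is $2$-Lipschitz for $|\cdot|_\infty$, and $\psi\circ f=p_n$ on $\mathcal V_n$. Hence
$$|\psi(f(y))-p_n(y)|\le3[y].\tag{15}$$

**The finite-dimensional part.** Let the $\omega_t$ be independent and uniform on $\{\pm1\}^k$, and put $\epsilon=1/\log n$. Apply Theorem 4, with error probability $\delta_n$, to
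$$U_t=\frac{f(X_t)+\epsilon\omega_t}{2\sqrt k}.$$
Let $\hat V$ and $\tilde V$ be the empirical covariances of $U$ on the main sample and on the pilot. Given the pilot, $\Gamma=2\sqrt{k/n}\,\tilde V^{1/2}B_n$ has a known Gaussian law. By Theorem 4(a) and Chebyshev's inequality for $B_n$, with probability at least $1-2\delta_n$,
$$|\sqrt nf(\bar X_n-\mu)-\Gamma|\le e_n,$$
where
$$e_n=\epsilon\sqrt n\,|\bar\omega_n|+2\sqrt k\Big(\frac{\hat\Delta_n}{\sqrt n}+\|\hat V^{1/2}-\tilde V^{1/2}\|\sqrt{k/\delta_n}\Big).$$
For i.i.d. data, $\operatorname{Cov}U\succeq\epsilon^2I/(4k)$. So $e_n\to0$ in probability, by Theorem 4(b) and $k\epsilon^2\to0$.

**The remainder.** We use the second half of the sample as a ghost sample. Let $m=n/2$, and let $\bar X'$ and $\bar X''$ be the means of the two halves. Let $s$ be $n^{-1/10}$ plus the pilot average of $[X_t]^2$, and put $\delta'=\min(\alpha/4,\sqrt s)$.

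By Hahn–Banach and separability, there is a functional $\phi$, measurable with respect to the pilot and the first half, such that
$$|\phi(y)|\le[y]\ \text{ for all }y,\qquad\phi(\bar X'-\mu)\ge[\bar X'-\mu]-1/n.$$
It follows that
$$[\bar X_n-\mu]\le\tfrac32[\bar X'-\bar X'']+\phi(\bar X''-\mu)+1/n .$$
Stop the second-half martingale $\sum\phi(X_t-\mu)$ when $\sum[X_t]^2$ first exceeds $ms$. The stopped martingale has second moment at most $ms+1$.

Set $e_n'=\infty$ if this threshold is crossed. Otherwise set
$$e'_n=\sqrt n\Big(\tfrac32[\bar X'-\bar X'']+\frac1n+\frac1m\sqrt{\frac{ms+1}{\delta'}}\Big).$$
This quantity is observable. By Chebyshev's inequality, $\sqrt n[\bar X_n-\mu]\le e'_n$ with probability at least $1-\delta'$.

For i.i.d. data, $\mathbb E[X]^2\to0$ by dominated convergence. The pilot and second-half averages of $[X_t]^2$ differ from this expectation by $O_P(n^{-1/8})$. So $s$ and $\delta'$ tend to zero in probability, and the threshold is crossed with vanishing probability. Under the central limit theorem, $\sqrt n(\bar X'-\bar X'')$ is tight, while $[\,\cdot\,]\to0$ uniformly on compact sets. Thus $e_n'\to0$ in probability.

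**Conclusion of (a).** Let $c_n$ be the conditional $(1-\alpha+\delta'+3\delta_n)$-quantile of $\psi(\Gamma)$, and define
$$r_n=(c_n+2e_n+3e_n')/\sqrt n .$$
By (15), $p_n(\bar X_n-\mu)\le r_n$ with probability at least $1-\alpha+\delta_n$.

Centered Gaussian vectors in $\mathbb R^k$ with covariances $S,S'$ can be coupled with mean squared distance $\|S^{1/2}-S'^{1/2}\|_{\rm HS}^2\le k\|S-S'\|$. For $\Gamma$ and $f(G)$, this bound is $k\epsilon^2+O_P(k^2n^{-1/8})$, which tends to zero. Also $[G]\to0$ almost surely. By (15), the conditional law of $\psi(\Gamma)$ therefore converges weakly, in probability, to the law of $p(G)$.

The support of $G$ is a linear subspace, so the support of $p(G)$ is an interval. Its quantile function is thus continuous on $(0,1)$. Hence $c_n$ converges in probability to the $(1-\alpha)$-quantile of $p(G)$.

**Proof of (b).** Apply the above to $(X_t,X_t\otimes X_t)/2$. These vectors lie in the unit ball of a Hilbert space, where the central limit theorem always holds. Use the seminorm
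$$p_n(y,\Xi)=\tfrac13\|\Xi-\tilde\mu\otimes y-y\otimes\tilde\mu\|,$$
where $\tilde\mu$ is the pilot mean. If $y$ and $\Xi$ are the errors of the empirical first and second moments, then
$$\hat V_n-\Sigma=\Xi-\bar X_n\otimes y-y\otimes\bar X_n+y\otimes y .$$
By (T1), $|y|\le a_n:=4\sqrt{\log(2/\delta_n)/n}$ with probability at least $1-\delta_n$. So
$$6r_n+2|\bar X_n-\tilde\mu|\,a_n+a_n^2$$
is a radius with coverage at least $1-\alpha$. For i.i.d. data, the last two terms are $o_P(n^{-1/2})$. The first has the required limit, by the displayed identity and $\tilde\mu\to\mu$. ∎

## References

1. D. Martinez-Taboada, A. Ramdas. Sharp empirical Bernstein inequalities for the variance of bounded random variables. ICML 2026; arXiv:2505.01987.
2. J. Romano, M. Wolf. Finite sample nonparametric inference and large sample efficiency. *Ann. Statist.* 28 (2000).
3. M. Austern, L. Mackey. Efficient concentration with Gaussian approximation. arXiv:2208.09922.
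4. N. Vlassis, P. Thomas. An exact distribution-free test for means of nonnegative random variables. Preprint, 2026.
5. J. Ming, A. Ramdas, Y. Shen, R. Wang, I. Waudby-Smith. A triply efficient finite-sample confidence interval for bounded means. arXiv:2607.18661.
6. D. Martinez-Taboada, A. Ramdas. Gaussian-efficient testing by betting on the mean of bounded data. arXiv:2608.21694.
7. A. Ramdas, D. Martinez-Taboada. Gaussian-efficient nonasymptotic confidence sets for unbounded means. arXiv:2610.42058.
8. D. Martinez-Taboada, A. Ramdas. Empirical Bernstein in smooth Banach spaces, *Ann. Appl. Probab.* (2026); and Intrinsic-dimension empirical Bernstein inequalities for bounded self-adjoint operators, arXiv:2605.15278.
9. J. Komlós, P. Major, G. Tusnády. An approximation of partial sums of independent RV's, and the sample DF, I and II. *Z. Wahrsch. Verw. Gebiete* 32 (1975), 34 (1976).
10. U. Einmahl. Extensions of results of Komlós, Major, and Tusnády to the multivariate case. *J. Multivariate Anal.* 28 (1989).
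11. A. Yu. Zaitsev. Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments. *ESAIM Probab. Stat.* 2 (1998), 41–108.
12. A. Zhai. A high-dimensional CLT in $W_2$ distance with near optimal convergence rate. *Probab. Theory Related Fields* 170 (2018).
13. R. Eldan, D. Mikulincer, A. Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.* 48 (2020).
14. F. Mies, A. Steland. Sequential Gaussian approximation for nonstationary time series in high dimensions. arXiv:2203.03237.
15. H. Ye, M. Austern. Computable bounds for strong approximations with applications. arXiv:2508.03833.
16. I. Waudby-Smith, A. Ramdas. Estimating means of bounded random variables by betting. *J. R. Stat. Soc. B* 86 (2024).
17. Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022.
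18. I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. *Ann. Probab.* 22 (1994).
19. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities.* Oxford University Press, 2013, Chapters 5 and 12.
20. R. Berger, D. Boos. P values maximized over a confidence set for the nuisance parameter. *J. Amer. Statist. Assoc.* 89 (1994).
21. A. Owen. *Empirical Likelihood.* Chapman & Hall/CRC, 2001.
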